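\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage{enumitem}
\usepackage[a4paper,margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\F{\mathcal{F}}
\def\vN{\mathcal{N}}
\def\uu{\mathsf{u}}
\def\rr{\mathsf{r}}
\def\eps{\varepsilon}
\def\sbs{\subseteq}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Lip}{Lip}
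\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Lipschitz-free spaces and unconditional ideals]{On the embeddability of Lipschitz-free spaces into unconditional ideals and Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a Banach space $Z$ is $L$-embedded in its bidual, then the associated projection satisfies $\|\Id-2P\|=1$. Let $X$ be a Banach space of dimension at least $2$. We show that if the Lipschitz-free space $\F(X)$ embeds linearly into $Z$ with distortion $D$, then every projection $P$ of $Z^{**}$ onto $Z$ satisfies $D\|\Id-2P\|^k\geq 2k+1$ for all $k$. The estimate holds for local projections too, and in that form it is exactly optimal for every separable $X$. In particular, $\F(X)$ is not isomorphic to a subspace of any space which is a $u$-ideal in its bidual. The same method shows that a Banach lattice containing $\F(X)$ contains $C[0,1]$. For noncommutative $L_1$-spaces we also obtain a nonlinear estimate on finite grids.
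\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The position of a Lipschitz-free space inside its bidual has attracted attention because of its bearing on the Lipschitz classification of Banach spaces. For the free space $\F(X)$ over a separable Banach space $X$, it is now known when there is a projection of $\F(X)^{**}$ onto $\F(X)$. C\'uth, Kalenda and Kaplick\'y \cite{CKK} found one for finite-dimensional $X$. Recently, C\'uth and Kalenda \cite{CuK} proved that one exists exactly when $X$ is isomorphic to a Hilbert space. They also proved, using \cite{B2} in dimension two, that a contractive one exists exactly when $X$ is a Hilbert space or $\dim(X)\leq2$.

One may then ask how good such a projection can be. Braga, Gartland, Lancien, Motakis, Perneck\'a and Schlumprecht \cite[Theorem A]{B1} showed that it is never an $L$-projection if $\dim(X)\geq 2$. The case $X=\ell_p$, $1<p<\infty$, is due to Proch\'azka and Rueda Zoca \cite{PRZ}. These results are isometric, although the argument of \cite{B1} survives a small bi-Lipschitz change of the metric \cite[Theorem 6.3]{B1}. On the isomorphic side, $\F(\R^2)$ does not embed into the particular $L$-embedded space $L_1$, by work of Kislyakov \cite{Kis} and of Naor and Schechtman \cite{NS}.

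In this paper we strengthen \cite[Theorem A]{B1} in three ways at once. We allow any equivalent norm on $\F(X)$, we allow any superspace, and we replace the $\ell_1$-decomposition of the bidual by a local unconditionality condition. We then compute exactly by how much this condition fails: no separable Banach space is further from it than $\F(\R^2)$. We first recall the two notions involved. Banach spaces are real throughout.

\subsection{Unconditional ideals}
A Banach space $Z$ is \emph{$L$-embedded} if some projection $P$ of $Z^{**}$ onto $Z$ satisfies $\|\varphi\|=\|P\varphi\|+\|\varphi-P\varphi\|$ on $Z^{**}$. Preduals of von Neumann algebras are the standard examples \cite[Chapter IV]{HWW}. The reflection $\Id-2P$ is then an isometry, and we retain only a local trace of this fact.

For $Z\neq\{0\}$, let $\uu(Z)$ be the infimum of all $C$ with the following property: for each finite-dimensional $H\sbs Z^{**}$ there is a linear map $L\colon H\to Z$ such that
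\begin{equation}\label{eq:u}
Lz=z\ \text{ for } z\in H\cap Z\qquad\text{and}\qquad \|\varphi-2L\varphi\|\leq C\|\varphi\|\ \text{ for }\varphi\in H.
\end{equation}
By local reflexivity, $1\leq \uu(Z)\leq3$. Also, $\uu(Z)\leq\|\Id-2P\|$ for every projection $P$ of $Z^{**}$ onto $Z$.

The space $Z$ is a \emph{$u$-ideal in its bidual} if $Z^\perp$ is the kernel of a projection $Q$ on $Z^{***}$ with $\|\Id-2Q\|=1$. By Godefroy, Kalton and Saphar \cite[Proposition 3.6]{GKS}, this is equivalent to $\uu(Z)=1$. Besides the $L$-embedded spaces, the class contains all $M$-embedded spaces and all order continuous Banach lattices. Its members need not be weakly sequentially complete or complemented in their biduals.

\subsection{Lipschitz-free spaces}
Let $M$ be a metric space with a base point $0$. The real Lipschitz functions on $M$ vanishing at $0$, normed by their Lipschitz constants, form the space $\Lip_0(M)$. The evaluations $\delta(x)$, $x\in M$, span a dense subspace of its predual $\F(M)$. If $A\sbs M$, then $\F(A)$ is isometric to the closed span of $\{\delta(x)-\delta(y):x,y\in A\}$ in $\F(M)$. A $1$-Lipschitz map between metric spaces induces a linear contraction between their free spaces. See \cite{GK,We} for these facts.

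\subsection{Main results}
A linear embedding $T$ has \emph{distortion} at most $D$ if, after rescaling, $\|\mu\|\leq\|T\mu\|\leq D\|\mu\|$ for all $\mu$. For $\lambda>1$, put
\[\Delta(\lambda)\coloneqq\max_{k=0,1,2,\ldots}\frac{2k+1}{\lambda^k}.\]
Thus $\Delta(\lambda)=3/\lambda$ for $5/3\leq\lambda\leq3$, and $\Delta(\lambda)\sim\frac{2}{e(\lambda-1)}$ as $\lambda\to1$.

\begin{thmA}[Proved as Corollaries \ref{cor:u} and \ref{cor:sharp}]
Let $X$ be a Banach space of dimension at least $2$.
\begin{enumerate}
\item If $\F(X)$ embeds linearly into a Banach space $Z$ with distortion $D$, then
\[D\,\uu(Z)^k\geq 2k+1\quad\text{for all } k\in\N.\]
In particular, $\F(X)$ is not isomorphic to a subspace of any space which is a $u$-ideal in its bidual.
\item Let $X$ be separable and $\lambda>1$. The infimum of the distortions of linear embeddings of $\F(X)$ into spaces $Z$ with $\uu(Z)\leq\lambda$ is exactly $\Delta(\lambda)$. If $X$ has the metric approximation property, the infimum is unchanged when $Z$ ranges only over renormings of $\F(X)$.
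\end{enumerate}
\end{thmA}

The case $Z=\F(X)$, $k=1$ already contains \cite[Theorem A]{B1}. It says that every projection of $\F(X)^{**}$ onto $\F(X)$ satisfies $\|\Id-2P\|\geq3$, whereas an $L$-projection would give $1$. The contractive projections mentioned above give exactly $3$. The upper bound $\Delta(\lambda)$ in (2) holds for every separable Banach space in place of $\F(X)$, which is the sense in which $\F(\R^2)$ is extremal.

The same proof determines the Banach lattices which contain $\F(\R^2)$.

\begin{thmB}[Proved as Corollary \ref{cor:lattice}]
Let $X$ be a Banach space of dimension at least $2$. A Banach lattice which contains an isomorphic copy of $\F(X)$ contains an isomorphic copy of $C[0,1]$, and hence of every separable Banach space.
\end{thmB}

Both theorems are proved for $\F(M)$ whenever a separable subset of $M$ contains uncountably many pairwise disjoint curve fragments. This covers all metric spaces containing a bi-Lipschitz copy of a planar set of positive measure, so the restriction on the distortion in \cite[Theorem 6.3]{B1} is unnecessary. By contrast, $\F(M)$ is $L$-embedded if $M$ is proper, geodesic and of locally finite length \cite{B2}.

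Let us outline the argument in the plane. Let $\mu=\delta(1,0)-\delta(0,0)$, viewed as the integral of the horizontal derivative along a segment. Take parallel segments converging to this one, and cut each into $q$ interlaced periodic sets of very small period. Averaging the horizontal derivative over these sets gives $q$ unit vectors on each segment, and their mean is close to $\mu$. We show in \S\ref{sec:r} that one can select a \emph{single} vector on each segment, and a convex combination $w$ of the selected vectors, so that $2\mu-w$ has norm at most about $D\,\uu(Z)$ in $Z$. The point is that cyclic shifts of the $q$ labels eliminate the unknown map $L$ of \eqref{eq:u}.

On the other hand, each selected set fills only a fraction $1/q$ of its segment. So a function with Lipschitz constant near $1$ can have slope $1$ on the original segment and slope $-1$ on all the selected sets. Hence $2\mu-w$ has norm almost $3$ in $\F(\R^2)$. In \S\ref{sec:main} we nest the construction $k$ times. Each level multiplies the upper bound by $\uu(Z)$ and adds $2$ to the lower bound. The resulting alternating sums are modelled on those which show that the Haar basis of $L_1$ is conditional. Integrated directional derivatives also underlie the lifting theorem of \cite{GK} and its use in \cite[Lemma 5.1]{B1}.

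Theorems A and B fail for bi-Lipschitz embeddings, since every separable metric space embeds in that sense into $c_0$ \cite{Ah}. For the standard $L$-embedded spaces, however, a separate argument gives a nonlinear and finite statement. Write $[n]^2=\{0,\ldots,n\}^2$, with the Euclidean metric.

\begin{thmC}[Proved as Theorem \ref{thm:nc}]
There is $c>0$ such that, for $n\geq3$, every bi-Lipschitz embedding of a ball of $\F([n]^2)$ into the predual of a von Neumann algebra has distortion at least $c\log n/\log\log n$. If $\dim(X)\geq2$, then $\F(X)$ does not coarse Lipschitz embed into any such predual.
\end{thmC}

This applies to embeddings of the planar earthmover metric into the trace class. For the target $L_1$, Naor and Schechtman \cite{NS} proved a lower bound of order $\sqrt{\log n}$ and gave an embedding with distortion $O(\log n)$, and Gartland and Ostrovskii \cite{GO} showed that $\log n$ is the right order. So Theorem C is optimal up to the factor $\log\log n$, which we have not been able to remove. We also do not know whether $\F(\R^2)$ admits a bi-Lipschitz embedding into some $L$-embedded space.

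\section{Preliminaries}\label{sec:prelim}

This section contains the two facts about metric spaces that we need, Lemmas \ref{lem:family} and~\ref{lem:slope}.

\subsection{Curve fragments}
Following \cite{AGPP}, a \emph{curve fragment} in $M$ is the image of a bi-Lipschitz embedding $\gamma\colon K\to M$, where $K\sbs\R$ is compact and has positive measure.

\begin{definition}
A metric space is \emph{thick} if one of its separable subsets contains uncountably many pairwise disjoint curve fragments.
\end{definition}

\begin{example}\label{ex:thick}
A space containing a bi-Lipschitz copy of a thick space is thick. By Fubini's theorem, measurable subsets of $\R^2$ of positive measure are thick. Hence so are Banach spaces and reversible Finsler manifolds of dimension at least $2$. Other examples are the product of $[0,1]$ with any uncountable separable metric space, the Sierpi\'nski carpet and the Heisenberg group.
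\end{example}

By Kirchheim's lemma \cite[Lemma 4]{Kir}, for every $\kappa>1$, each curve fragment contains a smaller one with a parametrization $\gamma\colon K\to M$ such that
\begin{equation}\label{eq:kappa}
\kappa^{-1}|x-y|\leq d(\gamma(x),\gamma(y))\leq|x-y|\quad\text{for all }x,y\in K.
\end{equation}

\begin{convention}\label{conv}
In the rest of this section, $M$ is separable and thick. We fix $\kappa>1$ and an integer $q\geq2$, and put
\[\theta\coloneqq\kappa\,\frac{q+1}{q-1}.\]
We regard $M$ as a subset of a separable Banach space $E$, with base point the origin. For $\mu\in\F(M)$ and a Lipschitz function $f\colon E\to\R$, we write $\langle f,\mu\rangle$ for $\langle f|_M-f(0),\mu\rangle$. We say that $\mu$ is \emph{carried by} $U\sbs E$ if $\langle f,\mu\rangle=0$ whenever $f$ vanishes on $U$.
\end{convention}

Each $\gamma$ satisfying \eqref{eq:kappa} gives a linear contraction $J_\gamma\colon L_1(\R)\to\F(M)$ with
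\begin{equation}\label{eq:J}
\langle f,J_\gamma p\rangle=\int_Kp(x)\,(f\circ\gamma)'(x)\,dx .
\end{equation}
Here the derivative is that of any Lipschitz extension of $f\circ\gamma$ to $\R$; it is determined almost everywhere on $K$. To see this, identify $L_1(\R)$ with $\F(\R)$ by $\langle\phi,p\rangle=\int p\phi'$. Then $p\mathbf 1_K$ annihilates all Lipschitz functions which are constant on $K$. So it lies in $\F(K)$, and $J_\gamma p$ is its image under the linearization of $\gamma$. Note that $J_\gamma p$ is carried by $\gamma(K)$.

\begin{lemma}\label{lem:family}
There is a non-empty family $\Gamma$ of parametrized fragments satisfying \eqref{eq:kappa} with the following property. For every $\gamma\colon K\to M$ in $\Gamma$ and every open $U\sbs E$ containing $\gamma(K)$, there are $\gamma_n\colon K_n\to M$ in $\Gamma$ and open sets $U_n\supseteq\gamma_n(K_n)$, $n\in\N$, such that:
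\begin{enumerate}
\item the closures of the $U_n$ are pairwise disjoint subsets of $U\setminus\gamma(K)$;
\item $\mathbf 1_{K_n}\to\mathbf 1_K$ in $L_1(\R)$, and $J_{\gamma_n}p\to J_\gamma p$ in norm for every $p\in L_1(\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with uncountably many maps $\gamma$ satisfying \eqref{eq:kappa} and having pairwise disjoint images. Let $(p_i)_i$ be dense in $L_1(\R)$, and let $\mathcal K(E)$ be the space of non-empty compact subsets of $E$ with the Hausdorff metric. Identify each $\gamma$ with the point
\[\big(\gamma(K),\mathbf 1_K,(J_\gamma p_i)_i\big)\in\mathcal K(E)\times L_1(\R)\times\F(M)^{\N}.\]
This product is separable and metrizable. Hence our uncountable family has a non-empty subfamily $\Gamma$ without isolated points.

Given $\gamma\in\Gamma$, take $\gamma_n\in\Gamma\setminus\{\gamma\}$ converging to $\gamma$. Since the $J_{\gamma_n}$ are contractions, (2) holds. Let $a_n$ and $b_n$ be the minimum and the maximum of $d(\cdot,\gamma(K))$ on $\gamma_n(K_n)$. Then $0<a_n\leq b_n\to0$. Pass to a subsequence with $4b_{n+1}<a_n$ for all $n$, and with the closed $2b_1$-neighborhood of $\gamma(K)$ contained in $U$. The sets
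\[U_n\coloneqq\{x\in E: a_n/2<d(x,\gamma(K))<2b_n\}\]
satisfy (1).
\end{proof}

\subsection{Prescribing slopes on sparse sets}
For $h>0$ and $s\in\Z_q=\{0,\ldots,q-1\}$, let
\[A_h^s\coloneqq\bigcup_{j\in\Z}\Big[\big(j+\tfrac sq\big)h,\ \big(j+\tfrac{s+1}q\big)h\Big).\]
These $q$ sets partition $\R$, and $\int_{A_h^s}p\to\frac1q\int p$ as $h\to0$ for every $p\in L_1(\R)$.

\begin{lemma}\label{lem:slope}
Let $\gamma\colon K\to M$ satisfy \eqref{eq:kappa}, and let $U\sbs E$ be an open set containing $\gamma(K)$. Every sufficiently small $h>0$ has the following property. For all $s\in\Z_q$, $\eta=\pm1$, $\Lambda\geq1$ and every $\Lambda$-Lipschitz $f\colon E\to\R$, there is a $\theta\Lambda$-Lipschitz $g\colon E\to\R$ such that
\[g=f\ \text{ on } E\setminus U\qquad\text{and}\qquad(g\circ\gamma)'=\eta\ \text{ a.e.\ on }K\cap A_h^s.\]
\end{lemma}

\begin{proof}
Choose $\rho>0$ so that $U$ contains the open $\rho$-neighborhood of $\gamma(K)$, and let $h\leq\frac{\theta-1}{\theta+1}\rho$. Let $\phi\colon\R\to\R$ be a $\Lambda$-Lipschitz extension of $f\circ\gamma$. Let $\psi$ be the continuous piecewise affine function which agrees with $\phi$ on $h\Z$, has slope $\eta$ on $A_h^s$, and has constant slope on each set $[jh,(j+1)h]\setminus A_h^s$. The latter slopes have modulus at most
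\[\frac{\Lambda+1/q}{1-1/q}\leq\frac{q+1}{q-1}\Lambda.\]
So $\psi$ is $(\theta\Lambda/\kappa)$-Lipschitz, and $|\psi-\phi|\leq(\theta+1)\Lambda h\leq(\theta-1)\Lambda\rho$.

Put $g=\psi\circ\gamma^{-1}$ on $\gamma(K)$ and $g=f$ on $E\setminus U$. Then $g$ is $\theta\Lambda$-Lipschitz on each of these sets. For $x\in\gamma(K)$ and $y\notin U$,
\[|g(x)-g(y)|\leq|f(x)-f(y)|+(\theta-1)\Lambda\rho\leq\theta\Lambda\|x-y\|.\]
Now extend $g$ to $E$ by McShane's theorem.
\end{proof}

\section{A reflection property of $u$-ideals and Banach lattices}\label{sec:r}

We now replace $\uu(Z)$ by a constant defined through sequences in $Z$. For a finite set $G$, we write $\avg_{s\in G}$ for $|G|^{-1}\sum_{s\in G}$.

\begin{definition}
Let $Z$ be a Banach space and $G$ a finite abelian group. An \emph{array} in $Z$ with \emph{center} $z$ is a bounded family $(z_n^s)_{n\in\N,s\in G}$ such that $\avg_sz_n^s\to z$ in norm. A \emph{mixture} of the array is a family $(w^t)_{t\in G}$ of the form
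\[w^t=\sum_n\alpha_nz_n^{t+\sigma(n)},\]
where $\alpha$ is a finitely supported probability vector on $\N$ and $\sigma\colon\N\to G$ is any map.

We let $\rr(Z)$ be the infimum of all $C$ such that, for every $G$, every array in the unit ball $B_Z$ with center $z$ has a mixture satisfying
\[\|2z-w^t\|\leq C\quad\text{for all }t\in G.\]
\end{definition}

Two features of mixtures will be used in \S\ref{sec:main}. Each $w^t$ involves only one vector for each $n$, and
\begin{equation}\label{eq:mean}
\avg_{t\in G}w^t=\sum_n\alpha_n\avg_{s\in G}z_n^s.
\end{equation}

\begin{proposition}\label{prop:ru}
For every non-zero Banach space $Z$, we have $\rr(Z)\leq\uu(Z)$.
\end{proposition}

\begin{proof}
Let $C>\uu(Z)$, and let $(z_n^s)$ be an array in $B_Z$ with center $z$. Fix a free ultrafilter on $\N$, and let $\varphi^s\in B_{Z^{**}}$ be the weak$^*$ limit of $(z_n^s)_n$ along it. Then $\avg_s\varphi^s=z$. Apply \eqref{eq:u} to the span of the $\varphi^s$, with a constant smaller than $C$. The vectors $y^s\coloneqq L\varphi^s\in Z$ satisfy
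\[\avg_{s\in G}y^s=z\qquad\text{and}\qquad\max_{s\in G}\|2y^s-\varphi^s\|<C.\]

So the sequence $\xi_n\coloneqq(2y^s-z_n^s)_{s\in G}$ in $\ell_\infty(G;Z)$ has a weak$^*$ cluster point of norm less than $C$ in the bidual $\ell_\infty(G;Z^{**})$. The convex hull of each tail of $(\xi_n)_n$ therefore contains a vector of norm less than $C$. Otherwise, some functional of norm one would be at least $C$ on that tail, and hence at the cluster point. Thus there are probability vectors $\beta^b$, $b\in G$, with pairwise disjoint finite supports, such that
\[\Big\|2y^s-\sum_n\beta_n^bz_n^s\Big\|<C\quad\text{for all }s,b\in G.\]
Put $\alpha=\avg_b\beta^b$, and let $\sigma=b$ on the support of $\beta^b$. For every $t\in G$ we have $\avg_by^{t+b}=z$. Hence
\[2z-w^t=\avg_{b\in G}\Big(2y^{t+b}-\sum_n\beta_n^bz_n^{t+b}\Big)\]
has norm less than $C$.
\end{proof}

For lattices we use the following part of a theorem of Lotz and Rosenthal.

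\begin{theorem}[\cite{LoR}]\label{thm:LR}
If a Banach lattice contains an order bounded sequence with no weakly Cauchy subsequence, then it has a subspace isomorphic to $C(\{0,1\}^\N)$, and hence one isomorphic to $C[0,1]$.
\end{theorem}

\begin{proposition}\label{prop:rlattice}
If a Banach lattice $Z$ has no subspace isomorphic to $C[0,1]$, then $\rr(Z)\leq1$.
\end{proposition}

\begin{proof}
An average of truncations will play the role of $L$. For $a\geq0$, put $\tau_a(x)=(x\wedge a)\vee(-a)$. We have
\begin{equation}\label{eq:trunc1}
|2\tau_a(x)-x|\leq|x|\qquad\text{and}\qquad|\tau_a(x)-\tau_a(x')|\leq|x-x'|.
\end{equation}
Moreover, for a finite family $(x^s)_{s\in G}$ and $v=\bigvee_s|x^s|$,
\begin{equation}\label{eq:trunc2}
\Big|\avg_s\tau_a(x^s)-\tau_a\big(\avg_sx^s\big)\Big|\leq4\big(v\wedge a-v\wedge\tfrac a2\big).
\end{equation}
Such lattice-linear inequalities hold in every vector lattice once they hold in $\R$. In $\R$, \eqref{eq:trunc1} is clear. In \eqref{eq:trunc2}, the left side vanishes if $v\leq a$, and the right side equals $2a$ if $v>a$.

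Let $(z_n^s)$ be an array in $B_Z$ with center $z$, and let $\eps>0$. Fix an integer $m>4|G|/\eps$ and put
\[\tau\coloneqq\frac1m\sum_{j=1}^m\tau_{2^j|z|},\qquad y_n^s\coloneqq\tau(z_n^s).\]
Then $\tau(z)=z$ and $|y_n^s|\leq2^m|z|$. By \eqref{eq:trunc1}, $\|2y_n^s-z_n^s\|\leq1$. The right side of \eqref{eq:trunc2} telescopes when summed over $a=2^j|z|$, so
\[\Big\|\avg_sy_n^s-z\Big\|\leq\frac{4|G|}m+\Big\|\avg_sz_n^s-z\Big\|.\]
After passing to a subsequence in $n$, we may assume that this is at most $\eps$ for all $n$. By Theorem \ref{thm:LR}, we may also assume that $(y_n^s)_n$ is weakly Cauchy for each $s$.

Choose an injection $(j,b)\mapsto n(j,b)$ of $\N\times G$ into $\N$. The sequence
\[\Big(\avg_{b\in G}\big(y_{n(j,b)}^{t+b}-y_j^{t+b}\big)\Big)_{t\in G},\qquad j\in\N,\]
is weakly null in $\ell_\infty(G;Z)$. By Mazur's theorem, it has a convex combination of norm at most $\eps$, with coefficients $\beta_j$, say. Put $\alpha_{n(j,b)}=\beta_j/|G|$ and $\sigma(n(j,b))=b$, and let $\alpha$ vanish elsewhere. Since $\avg_by_j^{t+b}$ is within $\eps$ of $z$ for all $j$ and $t$, we get $\|\sum_n\alpha_ny_n^{t+\sigma(n)}-z\|\leq2\eps$. Therefore, for all $t\in G$,
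\[\|2z-w^t\|\leq4\eps+\sum_n\alpha_n\big\|2y_n^{t+\sigma(n)}-z_n^{t+\sigma(n)}\big\|\leq1+4\eps.\qedhere\]
\end{proof}

\section{$\F(M)$ does not embed into a $u$-ideal if $M$ is thick}\label{sec:main}

The following estimate gives both Theorem A(1) and Theorem B.

\begin{theorem}\label{thm:main}
Let $M$ be a thick metric space. If $\F(M)$ embeds linearly into a Banach space $Z$ with distortion $D$, then $D\,\rr(Z)^k\geq2k+1$ for all $k\in\N$.
\end{theorem}

Passing to a subset, we may assume that $M$ is separable. We adopt Convention \ref{conv} and take $\Gamma$ from Lemma \ref{lem:family}. We also fix $C>\rr(Z)$ and a linear map $T\colon\F(M)\to Z$ with $\|\mu\|\leq\|T\mu\|\leq D\|\mu\|$ for all $\mu$. The nested construction is contained in the next lemma.

\begin{lemma}\label{lem:induction}
Let $k\geq0$ and $\eps>0$. Let $\gamma\colon K\to M$ belong to $\Gamma$, let $U\sbs E$ be an open set containing $\gamma(K)$, and let $p$ be a probability density vanishing off $K$. There is a family $(v^t)_{t\in\Z_q^k}$ of elements of $\F(M)$ carried by $U$ such that:
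\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|Tv^t\|\leq DC^k$ for all $t$;
\item $\|\avg_tv^t-J_\gamma p\|\leq\eps$;
\item if $t\in\Z_q^k$, $\eta=\pm1$, $\Lambda\geq1$, and $f\colon E\to\R$ is $\Lambda$-Lipschitz with $(f\circ\gamma)'=\eta$ a.e.\ on $\{p>0\}$, then there is a $\theta^k\Lambda$-Lipschitz $g\colon E\to\R$ such that
\[g=f\ \text{ on }E\setminus U\qquad\text{and}\qquad\langle g,v^t\rangle=(2k+1)\eta.\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=0$ the group is trivial, and we take the single vector $J_\gamma p$, with $g=f$ in (c). Assume the lemma for $k$, and let $\eps,\gamma,U,p$ be given. We prove it for $k+1$ in three steps, writing $G=\Z_q\times\Z_q^k$.

\smallskip\noindent\textbf{Step 1.} \emph{An array with center $J_\gamma p$.}

Take $\gamma_n\colon K_n\to M$ and $U_n$ from Lemma \ref{lem:family}. Then $p\mathbf 1_{K_n}\to p$ in $L_1(\R)$. After discarding finitely many terms, the probability densities $p_n\coloneqq p\mathbf 1_{K_n}/\int_{K_n}p$ are defined, and they converge to $p$. Choose $h_n>0$ so small that Lemma \ref{lem:slope} applies to $\gamma_n$, $U_n$ and $h_n$, and that the probability densities
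\[p_n^s\coloneqq\frac{p_n\mathbf 1_{A_{h_n}^s}}{\int_{A_{h_n}^s}p_n},\qquad s\in\Z_q,\]
are defined and satisfy $\|\avg_sp_n^s-p_n\|_1\leq1/n$.

Apply the inductive hypothesis to $1/n$, $\gamma_n$, $U_n$ and $p_n^s$. This gives vectors $v_n^{(s,t)}$, $(s,t)\in G$, which are carried by $U_n$ and satisfy $\|Tv_n^{(s,t)}\|\leq DC^k$. By (b),
\[\Big\|\avg_{\omega\in G}v_n^\omega-J_\gamma p\Big\|\leq\frac2n+\|p_n-p\|_1+\|J_{\gamma_n}p-J_\gamma p\|\longrightarrow0.\]
Discard finitely many more terms, so that the left side is always at most $\eps$.

\smallskip\noindent\textbf{Step 2.} \emph{Definition of the vectors, and proof of \textup{(a)} and \textup{(b)}.}

The array $(Tv_n^\omega)$ lies in $DC^kB_Z$ and has center $TJ_\gamma p$. Since $C>\rr(Z)$, there are a finitely supported probability vector $\alpha$ and a map $\sigma$ such that the vectors
\[v^\omega\coloneqq2J_\gamma p-\sum_n\alpha_nv_n^{\omega+\sigma(n)},\qquad\omega\in G,\]
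satisfy $\|Tv^\omega\|\leq DC^{k+1}$. They are carried by $U$. By \eqref{eq:mean},
\[\avg_{\omega\in G}v^\omega-J_\gamma p=\sum_n\alpha_n\Big(J_\gamma p-\avg_{\omega\in G}v_n^\omega\Big),\]
which has norm at most $\eps$.

\smallskip\noindent\textbf{Step 3.} \emph{Proof of \textup{(c)}.}

Fix $\omega\in G$, and let $\eta,\Lambda,f$ be as in (c). Let $n$ belong to the support of $\alpha$, and write $\omega+\sigma(n)=(s_n,t_n)$. By Lemma \ref{lem:slope}, there is a $\theta\Lambda$-Lipschitz function $f_n$ which equals $f$ off $U_n$ and satisfies $(f_n\circ\gamma_n)'=-\eta$ a.e.\ on $\{p_n^{s_n}>0\}$. The inductive hypothesis (c), applied to $f_n$, gives a $\theta^{k+1}\Lambda$-Lipschitz function $g_n$ which equals $f$ off $U_n$ and satisfies
\[\langle g_n,v_n^{(s_n,t_n)}\rangle=-(2k+1)\eta.\]

Let $g=g_n$ on $U_n$ for these finitely many $n$, and let $g=f$ elsewhere. The closures of the $U_n$ are pairwise disjoint, so each point of $E$ has a neighborhood on which $g$ agrees with one of the $g_n$. As $E$ is convex, $g$ is $\theta^{k+1}\Lambda$-Lipschitz. It agrees with $f$ off $U$ and on $\gamma(K)$. Thus $\langle g,J_\gamma p\rangle=\eta$ by \eqref{eq:J}. Since $v_n^{(s_n,t_n)}$ is carried by $U_n$,
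\[\langle g,v^\omega\rangle=2\eta-\sum_n\alpha_n\langle g_n,v_n^{(s_n,t_n)}\rangle=(2k+3)\eta.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:induction} with any $\gamma\in\Gamma$, with $U=E$ and $\eps=1$, and with $p$ the uniform density on $K$. Let $f\colon E\to\R$ be a $\kappa$-Lipschitz extension of $\gamma^{-1}$. Then $(f\circ\gamma)'=1$ a.e.\ on $K$. By (c) and (a), for any $t$,
\[2k+1\leq\kappa\theta^k\|v^t\|\leq\kappa\theta^k\|Tv^t\|\leq\kappa\theta^kDC^k.\]
Let $\kappa\to1$, $q\to\infty$ and $C\to\rr(Z)$.
\end{proof}

\begin{corollary}\label{cor:u}
Let $M$ be thick. If $\F(M)$ embeds linearly into $Z$ with distortion $D$, then $D\,\uu(Z)^k\geq2k+1$ for all $k\in\N$. In particular, $Z$ is not a $u$-ideal in its bidual, and $\uu(\F(M))=3$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:main} with Proposition \ref{prop:ru}. Taking $2k+1>D$ gives $\uu(Z)>1$, and taking $Z=\F(M)$, $D=k=1$ gives the last assertion.
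\end{proof}

\begin{corollary}\label{cor:lattice}
Let $M$ be thick. Every Banach lattice $Z$ with a subspace isomorphic to $\F(M)$ has a subspace isomorphic to $C[0,1]$.
\end{corollary}

\begin{proof}
Theorem \ref{thm:main} gives $\rr(Z)>1$. Apply Proposition \ref{prop:rlattice}.
\end{proof}

By Example \ref{ex:thick}, these corollaries contain Theorem A(1) and Theorem B.

\section{The estimate is optimal}\label{sec:sharp}

The matching upper bound uses the familiar device of renorming a space by a supremum over products of operators. We need the following theorem of Casazza and Kalton.

\begin{theorem}[\cite{CaK}]\label{thm:CK}
A separable Banach space with the metric approximation property admits finite-rank operators $R_j$ converging strongly to the identity, with $\limsup_j\|R_j\|\leq1$ and $R_iR_j=R_{\min(i,j)}$ whenever $i\neq j$.
\end{theorem}

For $C[0,1]$ one can simply take the partial sum projections of a monotone basis.

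\begin{proposition}\label{prop:renorm}
Let $Y\neq\{0\}$ be a separable Banach space with the metric approximation property, and let $\lambda>1$ and $\eps>0$. There is a norm $\tn{\cdot}$ on $Y$ such that
\[\|y\|\leq\tn{y}\leq(1+\eps)\Delta(\lambda)\|y\|\quad\text{for all }y\in Y,\qquad\text{and}\qquad\uu(Y,\tn{\cdot})\leq\lambda.\]
\end{proposition}

\begin{proof}
Take $(R_j)_j$ as in Theorem \ref{thm:CK}, with $\|R_j\|\leq1+\eps$ for all $j$. For $A=\{j_1<\cdots<j_k\}\sbs\N$, induction on $k$ gives
\[W_A\coloneqq\prod_{j\in A}(2R_j-\Id)=2\sum_{i=1}^k(-1)^{i-1}R_{j_i}+(-1)^k\Id,\]
where $W_\emptyset=\Id$. So $\|W_A\|\leq(1+\eps)(2k+1)$, and the norm
\[\tn{y}\coloneqq\sup\{\lambda^{-|A|}\|W_Ay\|:A\sbs\N\text{ finite}\}\]
satisfies the required inequalities.

Let $|A|=k$. If $j\notin A$, then $W_A(2R_j-\Id)=W_{A\cup\{j\}}$. Therefore
\[\lambda^{-k}\|W_A(2R_j-\Id)y\|\leq
\begin{cases}\lambda\tn{y},&j\notin A,\\
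3(1+\eps)^2(2k+1)\lambda^{-k}\tn{y},&j\in A.\end{cases}\]
Put $S_m=\frac1m\sum_{j=1}^mR_j$. At most $k$ of the indices $j\leq m$ lie in $A$, so
\[\tn{2S_m-\Id}\leq\lambda+\frac{3(1+\eps)^2}{m}\sup_{k\geq0}\frac{k(2k+1)}{\lambda^k}.\]
The right side tends to $\lambda$ as $m\to\infty$.

Now let $H\sbs Y^{**}$ be finite-dimensional, and let $Q$ be a projection of $H$ onto $H\cap Y$. Since $S_m$ has finite rank,
\[L_m\coloneqq S_m^{**}|_H+(\Id-S_m)Q\]
maps $H$ into $Y$. It is the identity on $H\cap Y$, and its second summand tends to $0$ in operator norm. So for each $C>\lambda$ and all large $m$, the map $L_m$ satisfies \eqref{eq:u} in the new norm.
\end{proof}

\begin{corollary}\label{cor:sharp}
Let $M$ be separable and thick, and let $\lambda>1$. The infimum of the distortions of linear embeddings of $\F(M)$ into spaces $Z$ with $\uu(Z)\leq\lambda$ equals $\Delta(\lambda)$. If $\F(M)$ has the metric approximation property, it suffices to consider renormings of $\F(M)$.
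\end{corollary}

\begin{proof}
The lower bound is Corollary \ref{cor:u}. For the upper bound, embed $\F(M)$ isometrically into $Y=C[0,1]$ and apply Proposition \ref{prop:renorm}. For the last assertion, take $Y=\F(M)$.
\end{proof}

By \cite[Theorem 5.3]{GK}, $\F(X)$ has the metric approximation property whenever the Banach space $X$ does. This completes the proof of Theorem A.

\section{Finite grids and noncommutative $L_1$-spaces}\label{sec:nc}

In this section $\vN$ is a von Neumann algebra, and its predual $\vN_*$ is regarded as a real Banach space. We first show that approximate midpoints in $\vN_*$ have small random sums.

\begin{lemma}\label{lem:nc}
Let $z,w_1,\ldots,w_m\in\vN_*$, and let $\eps_1,\ldots,\eps_m$ be independent uniform random signs. Then
\[\E\Big\|\sum_{j=1}^m\eps_jw_j\Big\|\leq2\sqrt m\,\|z\|+\sum_{j=1}^m\big(\|z+w_j\|+\|z-w_j\|-2\|z\|\big).\]
\end{lemma}

\begin{proof}
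Choose a contraction $v\in\vN$ with $z(v)=\|z\|$, and dilate it to a unitary $V\in M_2(\vN)$ with $V_{11}=v$. Sending $\varphi\in\vN_*$ to the functional $x\mapsto\varphi((Vx)_{11})$ embeds $\vN_*$ isometrically into $M_2(\vN)_*$. The image of $z$ attains its norm at the identity, so it is positive. We may therefore assume that $z\geq0$.

Let $d_j$ be the $j$-th term of the last sum in the statement. If $a\in\vN$ is a self-adjoint contraction and $\zeta\in\{1,i\}$, then $1-|a|\pm\zeta a$ are contractions, by functional calculus. Evaluating $z\pm w_j$ at them, with matching signs, and adding gives
\begin{equation}\label{eq:nc}
\re w_j(\zeta a)\leq z(|a|)+d_j/2.
\end{equation}

For each choice of signs, pick a contraction at which $\sum_j\eps_jw_j$ attains its norm, and write it as $A+iB$ with $A,B$ self-adjoint contractions. Put $a_j=\E\,\eps_jA$ and $b_j=\E\,\eps_jB$. Then
\[\E\Big\|\sum_j\eps_jw_j\Big\|=\sum_j\big(\re w_j(a_j)+\re w_j(ib_j)\big).\]
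Expanding $\E(A-\sum_j\eps_ja_j)^2\geq0$ gives $\sum_ja_j^2\leq\E A^2\leq1$. By the Cauchy--Schwarz inequality,
\[\sum_jz(|a_j|)\leq\sum_j\big(\|z\|\,z(a_j^2)\big)^{1/2}\leq\sqrt m\,\|z\|,\]
and the same holds for the $b_j$. The lemma now follows from \eqref{eq:nc}.
\end{proof}

The next proof compares lengths of rows at successive scales, as in coarse differentiation (see \cite{LeR}). Randomly signed test measures at each scale also appear in \cite{GO}.

\begin{proposition}\label{prop:grid}
Let $D\in\N$. If $\F([n]^2)$ embeds linearly into $\vN_*$ with distortion at most $D$, then $n<(2^{11}D^3)^{4D}$.
\end{proposition}

\begin{proof}
Put $m=64D^2$ and $R=32Dm=2^{11}D^3$. If the conclusion fails, we may pass to a subgrid and assume that $n=R^{4D}$. Normalize the embedding $T$ so that $\|\mu\|\leq\|T\mu\|\leq D\|\mu\|$, and let $F=T\circ\delta$. For $0\leq k\leq4D$ and $h=R^k$, let $V_k$ be the average of
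\[h^{-1}\|F(x+h,y)-F(x,y)\|\]
over $x\in h\Z\cap[0,n)$ and $y\in\Z\cap[0,n)$. Then $1\leq V_k\leq D$. We reach a contradiction by showing that $V_k-V_{k+1}\geq1/4$ for every $k<4D$.

Let $h=R^k$ and $H=Rh$. Since $mh$ divides $n$, the set $\Z\cap[0,n)$ splits into arithmetic progressions of length $m$ and step $h$. Fix one of them, $y_1,\ldots,y_m$, and fix $x\in H\Z\cap[0,n)$. For $0\leq l<R$, put $e_{j,l}=F(x+(l+1)h,y_j)-F(x+lh,y_j)$, and let
\[z_j=\sum_le_{j,l},\qquad w_j=\sum_l(-1)^le_{j,l},\qquad\ell_j=\sum_l\|e_{j,l}\|.\]
Then $\|z_j+w_j\|+\|z_j-w_j\|\leq2\ell_j$. Since $F$ is $D$-Lipschitz, we also have $\|z_1\|\leq DH$ and $\|z_j-z_1\|\leq2Dmh$.

The points $(x+lh,y_j)$, $0\leq l\leq R$, $1\leq j\leq m$, are $h$-separated. So, for any signs $\eps_j$, the function with value $\eps_j(-1)^{l+1}h/2$ at $(x+lh,y_j)$ is $1$-Lipschitz. Testing against it gives $\|\sum_j\eps_jw_j\|\geq mH$. Lemma \ref{lem:nc}, with $z=z_1$, now yields
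\[mH\leq2\sqrt m\,DH+2\sum_j(\ell_j-\|z_j\|)+8Dm^2h.\]
The first and last terms on the right both equal $mH/4$. Hence
\[\frac1m\sum_j\frac{\ell_j-\|z_j\|}{H}\geq\frac14.\]
Averaging over $x$ and over the progressions gives $V_k-V_{k+1}\geq1/4$.
\end{proof}

Two known results let us pass to nonlinear maps. First, ultrapowers of von Neumann algebra preduals are again such preduals \cite{Gr}; so are their biduals, since $\vN^{**}$ is a von Neumann algebra. Second, if a separable Banach space admits a bi-Lipschitz embedding into a Banach space $Z$ with distortion $D$, then it embeds linearly into $Z^{**}$ with distortion at most $D$ (Heinrich and Mankiewicz \cite{HM}; see also \cite[Chapter 7]{BL}). Recall that a \emph{coarse Lipschitz embedding} between Banach spaces is a map satisfying bi-Lipschitz estimates for all sufficiently distant pairs of points.

\begin{theorem}\label{thm:nc}
There is a universal $c>0$ such that, for $n\geq3$, every bi-Lipschitz embedding of a ball of $\F([n]^2)$ into $\vN_*$ has distortion at least $c\log n/\log\log n$. If $X$ is a Banach space with $\dim(X)\geq2$, then $\F(X)$ does not coarse Lipschitz embed into $\vN_*$.
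\end{theorem}

\begin{proof}
Let $\Phi$ embed a ball with distortion $D$. We may assume that the ball is centered at $0$ and that $\Phi(0)=0$. The map $\mu\mapsto(j\Phi(\mu/j))_j$, whose terms are defined for large $j$, embeds all of $\F([n]^2)$ into an ultrapower of $\vN_*$ with distortion at most $D$. By the two results above, $\F([n]^2)$ embeds linearly into a von Neumann algebra predual with distortion at most $D$. Proposition \ref{prop:grid} gives $\log n\leq4\lceil D\rceil\log(2^{11}\lceil D\rceil^3)$, and the first assertion follows.

If $\Phi\colon\F(X)\to\vN_*$ is a coarse Lipschitz embedding, then $\mu\mapsto(\Phi(j\mu)/j)_j$ is a bi-Lipschitz embedding of $\F(X)$ into an ultrapower of $\vN_*$. But $\F(X)$ contains an isomorphic copy of $\F(\R^2)$, which contains every $\F([n]^2)$ isometrically. This contradicts the first assertion.
\end{proof}

The probability measures on $[n]^2$, with the earthmover metric, form a simplex with non-empty interior in $\F([n]^2)$. So the lower bound of Theorem \ref{thm:nc} applies to them as well.

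\end{document}
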